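\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hs}{H_{\mathrm s}}
\newcommand{\hco}{h_{\mathrm{co}}}
\newcommand{\cno}{c_{\mathrm{no}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\ran}{\operatorname{Ran}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\smallskip\noindent\underline{Step #1}.}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}
\title{\bf The Crossover from London to Casimir--Polder Forces\\ in Non-Relativistic QED}
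\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study two neutral atoms with static nuclei, minimally coupled to the
quantized radiation field. The ultraviolet cutoff is at the rest energy of the
electron, and there is no infrared cutoff. We prove that the interaction energy
is given by the Casimir--Polder integral over imaginary frequencies, with a
relative error that vanishes as the fine structure constant $\alpha$ tends to
zero and the distance $r$, in Bohr radii, tends to infinity. No relation between
the two limits is required. This yields London's law for $1\ll r\ll1/\alpha$,
and its crossover to the retarded law at $r\approx1/\alpha$. We also prove norm
resolvent convergence to the Schr\"odinger theory as $\alpha\to0$. For hydrogen,
these results settle the conjectures of Miyao and Spohn on the scale dependence
of the van der Waals potential.

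The proof rests on the separation of soft and hard photons by which Fr\"ohlich,
Griesemer and Sigal obtained a Mourre estimate near the ground state energy.
\end{abstract}

\section{Introduction}

Two neutral atoms attract one another because the fluctuating dipole moment of
each polarizes the other. If the electric field acts instantaneously, the
resulting energy at distance $r$ is London's $-C_6r^{-6}$ \cite{Lo}. This law
must fail once light needs longer to pass between the atoms than the dipoles
need to change. In atomic units, where the speed of light is $c=1/\alpha$, this
happens at $r\approx1/\alpha$. Using fourth order perturbation theory, Casimir
and Polder \cite{CP} found the interaction energy $-\alpha^6\hco(\alpha r)$,
where
\begin{equation}\label{hco}
 \hco(\rho)=\frac1{\pi\rho^6}\int_0^\infty\beta_1(\nu)\beta_2(\nu)\,
 e^{-2\nu\rho}P(\nu\rho)\,d\nu,\qquad P(t)=t^4+2t^3+5t^2+6t+3,
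\end{equation}
and $\beta_j(\nu)$ is the polarizability of atom $j$ at frequency $i\nu$. The
function $\hco$ behaves like $\rho^{-6}$ for small $\rho$ and like $\rho^{-7}$
for large $\rho$. In a theory with photons, London's law thus describes only an
intermediate range of distances, and this range is wide only because $\alpha$ is
small. The aim of this paper is to derive \eqref{hco}, and with it London's law,
from the Hamiltonian of non-relativistic QED.

That Hamiltonian is
\[
 H(r)=\sum_{i=1}^N\tfrac12:\!(p_i+A(x_i))^2\!:+\,V_r+H_f ,
\]
where $A$ is the quantized vector potential, $H_f$ the field energy, and $V_r$
the electrostatic energy of the electrons and of two nuclei at distance $r$. All
charges are smeared over a Compton wavelength. Let $E(r)$ be the ground state
energy of $H(r)$, and let $E_1,E_2$ be those of the separate atoms. Our first
main result is that
\begin{equation}\label{intro-main}
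 \frac{E(r)-E_1-E_2}{\alpha^6\hco(\alpha r)}\longrightarrow-1,
 \qquad(\alpha\to0,\ r\to\infty),
\end{equation}
along any path in the $(\alpha,r)$-plane. The atoms are assumed to have simple
ground states, and it must cost energy to move an electron from one to the
other. Both conditions refer to the Schr\"odinger theory, and both hold for
hydrogen. Our second main result covers bounded $r$: after subtraction of a
self-energy, $H(r)$ approaches the Schr\"odinger operator plus $H_f$ in the norm
resolvent sense.

For two hydrogen atoms, Miyao and Spohn \cite{MS2} conjectured \eqref{intro-main}
along the paths $r=\alpha^{1-\gamma}R$, $\gamma>1$, and they conjectured strong
resolvent convergence. There are three obstacles. At the crossover the
interaction energy is of order $\alpha^6$, while the self-energy of each electron
is of order one, so that one cannot hope to expand $E(r)$ and $E_j$ separately
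and subtract. Next, these energies are not isolated in the spectrum. Finally,
the norm of the coupling function diverges like $\alpha^{-1/2}$.

Our method comes from a paper on a different subject. To prove a Mourre estimate
at energy $\sigma$ above the ground state, Fr\"ohlich, Griesemer and Sigal
\cite{FGS} divide the photons into hard and soft ones at that energy. The atom
with its hard photons has a spectral gap, and it drops out of their commutator
by the virial theorem. The soft photons are almost free after a gauge
transformation that acts on them alone. As a result, states of low energy are
close in norm to products of the ground state of the gapped system with states
of soft photons. We need no positive commutator, but we use this mechanism, with
the dividing scale set by the distance between the atoms. The main steps are as
follows.

1. We divide the photons at the wave number $\sigma=r^{-49/50}$, which is
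slightly larger than $1/r$. An atom coupled to the hard photons only has a gap
of order $g_\sigma=\min(1,c\sigma)$. The gauge transformation of the soft
photons puts their coupling into multipole form and cancels the Coulomb
interaction between the atoms.

2. We give each atom its own copy of the hard field, by a rotation in the
doubled one-photon space. The derivative of the ground state energy with respect
to the angle is an oscillatory integral, which decays faster than any power of
$r$. Here the stationarity of the ground state does the work that the virial
theorem does in \cite{FGS}.

3. From the product structure of the states of low energy we deduce that a
dipole operator, applied to the ground state, has spectral weight
$O(\lambda^{3/2})$ below the excitation energy $\lambda$. Hence the
polarizabilities stay bounded when the gap closes.

4. We multiply the soft couplings of the two atoms by parameters $z_1,z_2$. By
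Step 3, and after removal of the very softest photons, the ground state energy
is analytic on a polydisc of radius almost $\sigma^{-4/5}$. The self-energies
cancel identically, and only the coefficient of $z_1^2z_2^2$ is large enough to
matter. It yields \eqref{hco}.

We end with an account of earlier work. Without photons, the $r^{-6}$ law is
well understood through the work of Morgan and Simon \cite{MoSi}, Lieb and
Thirring \cite{LT}, and Anapolitanos and Sigal \cite{AS}. Our condition on
electron transfer and its use in a localization argument are taken from
\cite{AS}. With photons, the closest work is that of Miyao and Spohn
\cite{MS1,MS2}. They write the interaction energy as a functional integral with
respect to two independent atoms and evaluate the second cumulant. That the
higher cumulants are negligible is an assumption there, and in \cite{MS2} so is
the replacement of the dressed atom by the Schr\"odinger atom. Miyao \cite{Mi}
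proves an $r^{-7}$ law for harmonically bound electrons in the dipole
approximation, and also reviews Koppen's term by term analysis of the
perturbation series. Olivieri \cite{Ol} treats an atom near a wall in the dipole
approximation with at most one photon. We know of no earlier derivation of
London's law, or of the crossover, for the full Hamiltonian.

Several of our tools are classical. The gauge transformation is the one of Power
and Zienau \cite{PZ}. Photon number bounds from the pull-through formula go back,
for this model, to \cite{BFS,GLL}, and our localization estimate is a variant of
the one in \cite{Gr}. The two-photon vector used in Section~\ref{sec:schr} is
familiar from expansions of the binding energy of hydrogen \cite{HS,BCVV}.

\section{Notations and Main Results}\label{sec:main}

We use atomic units, so that $c=1/\alpha$, and we assume $\alpha\le1$. Let $\F$
be the symmetric Fock space over $\{f\in L^2(\R^3;\C^3):k\cdot f(k)=0\}$, with
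vacuum $\Omega$. We set $\omega(k)=c|k|$, $H_f=\mathrm d\Gamma(\omega)$,
$P_f=\mathrm d\Gamma(k)$ and $\phi(f)=a(f)+a^*(f)$. The relations
\[
 \|a(f)u\|\le\|\omega^{-1/2}f\|\,\|H_f^{1/2}u\|,\qquad
 \|a^*(f)u\|^2=\|a(f)u\|^2+\|f\|^2\|u\|^2
\]
will be used without comment. Fix a real, radial Schwartz function $\kappa$ with
$\kappa(0)=1$, let $\Pi(k)$ be the projection onto $k^\perp$, and define
\[
 G_x(k)=\frac{\kappa(k/c)}{2\pi\sqrt{\omega(k)}}\,e^{-ik\cdot x}\,\Pi(k),\qquad
 v(x)=\frac1{2\pi^2}\int\frac{\kappa(k/c)^2}{|k|^2}\,e^{ik\cdot x}\,dk .
\]
The vector potential $A(x)=\phi(G_x)$ is the triple of field operators belonging
to the three columns of $G_x$. The smeared Coulomb potential $v$ satisfies, by
Newton's theorem,
\begin{equation}\label{newton}
 |v(x)|\le C|x|^{-1},\qquad\big|v(x)-|x|^{-1}\big|\le C\alpha|x|^{-2}.
\end{equation}

The space of $N$ electrons is either $L^2(\R^{3N})$ or $\wedge^NL^2(\R^3;\C^q)$,
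with the same choice for all $N$. As in \cite{CP,MS2}, spin is not coupled to the
field. On the tensor product of this space with $\F$ we set
\[
 T_N=\sum_{i=1}^N\tfrac12\big((p_i+A(x_i))^2-\cno\big)+H_f,\qquad
 \cno=\|G_0\|^2=O(c).
\]
Hamiltonians are defined by their quadratic forms, written $T(u,u')$ and $T(u)$,
on the space with norm
$\|u\|_1^2=\sum_i\|p_iu\|^2+\|H_f^{1/2}u\|^2+\|u\|^2$. These forms are closed for
small $\alpha$ by Proposition~\ref{dress}.

Atom $j\in\{1,2\}$ has nuclear charge $Z_j\in\mathbb N$. With $n$ electrons its
potential is $V_{j,n}=\sum_{i<l}v(x_i-x_l)-Z_j\sum_iv(x_i)$. We put
$H_j=T_{Z_j}+V_{j,Z_j}$ and $E_j=\inf\spec H_j$. For nuclei at $y_1,y_2$, with
$r=|y_1-y_2|$ and $N=Z_1+Z_2$, we put
\[
 H(r)=T_N+\sum_{i<l}v(x_i-x_l)-\sum_{i,j}Z_jv(x_i-y_j)+Z_1Z_2v(y_1-y_2),
 \qquad E(r)=\inf\spec H(r).
\]

A superscript $S$ refers to the Schr\"odinger theory, in which there are no
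photons and $v$ is replaced by $|x|^{-1}$. Let $E_j^S(n)$ be the ground state
energy of $\frac12\sum_ip_i^2+V^S_{j,n}$, with $E_j^S(0)=0$, and let
$E_j^S=E_j^S(Z_j)$. We assume:
\begin{itemize}
\item[(i)] $E_j^S$ is a simple eigenvalue of $H_j^S$, for $j=1,2$.
\item[(ii)] $E_1^S(n_1)+E_2^S(n_2)>E_1^S+E_2^S$ whenever $n_1+n_2\le N$ and
$(n_1,n_2)\ne(Z_1,Z_2)$.
\end{itemize}
By (ii) and the HVZ theorem, $E_j^S$ is isolated. We fix $\delta\in(0,1/2]$ such
that the rest of the spectrum of $H_j^S$ lies in $[E_j^S+4\delta,\infty)$ for
both atoms. Let $\varphi_j$ be the normalized ground state, let
$d=\sum_ix_{i,3}$, and let $\mu_j$ be the spectral measure of $H_j^S-E_j^S$ in
the state $d\varphi_j$. The polarizability in \eqref{hco} is
\[
 \beta_j(\nu)=\int\frac{2\lambda}{\lambda^2+\nu^2}\,d\mu_j(\lambda).
\]
The model of \cite{MS2}, with a smooth charge distribution, is the case
$Z_1=Z_2=1$ on $L^2(\R^6)\otimes\F$. There (i) is clear, and (ii) reduces to
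$E^S_j(2)>-1$. This holds because $-1$ is an isolated simple eigenvalue when the
repulsion is dropped, and the repulsion is strictly positive.

\begin{theorem}[\textbf{Crossover formula}]\label{thm:main}
Assume (i) and (ii). For every $\eps>0$ there are $\alpha_0>0$ and $r_0<\infty$
such that, for all $\alpha\le\alpha_0$ and all $r\ge r_0$,
\[
 \big|E(r)-E_1-E_2+\alpha^6\hco(\alpha r)\big|\le\eps\,\alpha^6\hco(\alpha r).
\]
\end{theorem}

By dominated convergence, $\rho^6\hco(\rho)\to C_6=\frac3\pi\int_0^\infty
\beta_1\beta_2\,d\nu$ as $\rho\to0$, and $\rho^7\hco(\rho)\to
C_7=\frac{23}{4\pi}\beta_1(0)\beta_2(0)$ as $\rho\to\infty$. In the units
$\hbar=m=c=1$ of \cite{MS2}, our lengths are multiplied by $1/\alpha$ and our
energies by $\alpha^2$. In those units, Theorem~\ref{thm:main} shows that the
interaction energy at distance $\alpha^{-\gamma}R$ is asymptotic, as
$\alpha\to0$, to
\[
 -\alpha^{6\gamma-4}C_6R^{-6}\quad(1<\gamma<2),\qquad
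 -\alpha^8\hco(R)\quad(\gamma=2),\qquad
 -\alpha^{7\gamma-6}C_7R^{-7}\quad(\gamma>2).
\]
These are the three laws predicted in \cite[Section 2.2]{MS2}. The exact
asymptotics as $r\to\infty$ at fixed $\alpha$ is a different question, which we
do not address.

To state the second result, let
\[
 a_0=\big\langle\xi^0,(\tfrac12P_f^2+H_f)^{-1}\xi^0\big\rangle,\qquad
 \xi^0=\tfrac12a^*(G_0)\cdot a^*(G_0)\Omega .
\]
The substitution $k\to ck$ shows that $a_0$ is independent of $\alpha$.

\begin{theorem}[\textbf{Schr\"odinger limit}]\label{thm:schr}
Let $V$ be a fixed, permutation symmetric, real linear combination of terms
$v(x_i-x_l)$ and $v(x_i-y)$, and let $H^S=\frac12\sum_ip_i^2+V^S$. Then, for
$M$ large and $\alpha$ small, uniformly in the points $y$,
\[
 \big\|(T_N+V+Na_0+M)^{-1}-(H^S+H_f+M)^{-1}\big\|\le C\alpha^{1/2}.
\]
In particular, $\inf\spec(T_N+V)=\inf\spec H^S-Na_0+O(\alpha^{1/2})$.
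\end{theorem}

A dilatation of the photon momenta makes $H_f$ independent of $\alpha$. The case
$V=0$, $N\le2$ is then the resolvent conjecture of \cite[Section 2.1]{MS2}, with
norm convergence in place of strong convergence. The last assertion determines
$E(r)$ up to $O(\alpha^{1/2})$ for all $r\ge0$, and so covers the remaining
scales $0\le\gamma\le1$.

\section{Proof of the Crossover Formula}\label{sec:proof}

This section contains the proof of Theorem~\ref{thm:main}. It uses
Section~\ref{sec:schr} and the lemmas of Appendix~\ref{app}, whose proofs need
only the definitions given below.

The parameters $\alpha$ and $\sigma$ are small, and constants depend on neither
of them, nor on $r$. We set
\[
 L_\sigma=(\log\sigma)^2,\qquad g_\sigma=\min(1,c\sigma)\ge\sigma .
\]
We write $X\lesssim Y$ if $X\le CL_\sigma^CY$, and $O(\sigma^\infty)$ for a
quantity bounded by $C_n\sigma^n$ for every $n$. Note that
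$e^{-aL_\sigma}=O(\sigma^\infty)$ for $a>0$. The symbol $o(1)$ refers to the
joint limit $(\alpha,\sigma)\to(0,0)$.

Choose smooth radial functions $0\le\chi_1,\chi^1\le1$ with
$\chi_1^2+(\chi^1)^2=1$, such that $\chi_1=1$ for $|k|\le1$ and $\chi_1=0$ for
$|k|\ge2$. Let $\chi_\sigma(k)=\chi_1(k/\sigma)$ and
$\chi^\sigma(k)=\chi^1(k/\sigma)$. The isometry
$f\mapsto(\chi^\sigma f,\chi_\sigma f)$ commutes with $\omega$. Its second
quantization replaces the field by the sum of two independent fields, a hard one
with modes $|k|\ge\sigma$ and a soft one with modes $|k|\le2\sigma$. We call this
\emph{splitting at $\sigma$}. It only adds uncoupled modes to a Hamiltonian.
Hence the ground state energy is unchanged, and the original Hilbert space is
embedded as a reducing subspace. The energy of the soft field is denoted by
$\Hs$.

Consider an atom with nucleus at $y$ and electrons at $y+x_i$, confined by
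Dirichlet conditions to $|x_i|<L_\sigma$. Let $\zeta$ be a real radial function
with $|\zeta|\le1$ and support in $|k|\le2\sigma$. The soft fields are
\[
 A_\zeta(x)=\phi(\zeta G_x),\qquad\bE(x)=\phi(-i\omega\zeta G_x),\qquad
 \bB=c\operatorname{curl}A_\zeta .
\]
We define the gauge transformation
\begin{equation}\label{U}
 U=e^{i\phi(\lambda_x)},\qquad
 \lambda_x=\sum_i\int_0^1\zeta\,G_{y+tx_i}\,x_i\,dt .
\end{equation}
It preserves the form domain, since $x$ is bounded. All components of $A_\zeta$
at all points commute, and $Ua(k)U^*=a(k)-i\lambda_x(k)$. Therefore
\begin{align*}
 U\big(p_i+A_\zeta(y+x_i)\big)U^*&=p_i+b_i,&
 b_i&=\frac1c\int_0^1t\,\bB(y+tx_i)\times x_i\,dt,\\
 U\Hs U^*&=\Hs+\sum_i\int_0^1x_i\cdot\bE(y+tx_i)\,dt+N_\zeta(x),&
 N_\zeta(x)&=\|\omega^{1/2}\lambda_x\|^2 .
\end{align*}
The function $N_\zeta$ is rotation invariant, independent of $y$ and linear in
$\zeta^2$, and $0\le N_\zeta\lesssim\sigma^3$.

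The \emph{infrared cutoff atom} is defined, with the index $j$ suppressed, by
\[
 H^\sigma=\sum_{i=1}^Z\tfrac12(\pi_i^2-\cno)+V_{j,Z}+N_{\chi_\sigma}+H_f,
 \qquad\pi_i=p_i+\phi(\chi^\sigma G_{x_i}).
\]
It acts on the hard photons and on electrons confined to $|x_i|<L_\sigma$. Let
$E^\sigma=\inf\spec H^\sigma$, $K=K^\sigma=H^\sigma-E^\sigma$ and
$\|u\|_K=\|(K+1)^{1/2}u\|$. By Proposition~\ref{dress}, $\|\cdot\|_K$ and
$\|\cdot\|_1$ are equivalent, uniformly in $\alpha$ and $\sigma$. Hence
\begin{equation}\label{pibound}
 \|\pi_iu\|\le Cc^{1/2}\|u\|_K .
\end{equation}
By Lemma~\ref{gap}, $K$ has a simple eigenvalue $0$, with normalized eigenvector
$\Psi^\sigma$, and the rest of its spectrum lies in $[\delta g_\sigma,\infty)$.

Splitting at $\sigma$ and applying $U$ with $\zeta=\chi_\sigma$ transforms the
confined atom into $H^\sigma+\Hs+W+Y$, where
\begin{equation}\label{WY}
 W=\sum_i\Big(\int_0^1x_i\cdot\bE(y+tx_i)\,dt
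 +\tfrac12(\pi_i\cdot b_i+b_i\cdot\pi_i)\Big),\qquad Y=\tfrac12\sum_ib_i^2 .
\end{equation}

\begin{lemma}\label{soft}
For every $\zeta$ as above,
\[
 |W(u,u')|\lesssim\sigma^{3/2}\big(\|u\|_K\|\Hs^{1/2}u'\|
 +\|\Hs^{1/2}u\|\,\|u'\|_K\big),\qquad
 \|b_iu\|\lesssim\sigma^{3/2}\|(\Hs+g_\sigma)^{1/2}u\| .
\]
\end{lemma}

\begin{proof}
The coupling functions of $\bE$ and $\bB$ are bounded by $C\omega^{1/2}$. Since
$\pi_i\cdot b_i=b_i\cdot\pi_i-i\operatorname{div}b_i$, we can write
\begin{equation}\label{wk}
 W=\int_{|k|\le2\sigma}\big(w(k)\cdot a^*(k)+w(k)^*\cdot a(k)\big)\,dk,
 \qquad\|w(k)u\|\lesssim\omega^{1/2}\|u\|_K,
\end{equation}
where $w(k)$ acts on the electrons and the hard photons, and \eqref{pibound} was
used. The first bound follows by applying the Cauchy--Schwarz inequality to
$\int\sprod{w(k)u}{a(k)u'}dk$. The coupling function $f$ of $b_i$ obeys
$\|\omega^{-1/2}f\|^2\lesssim\sigma^3$ and
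$\|f\|^2\lesssim\sigma^4/c\le\sigma^3g_\sigma$. This gives the second bound.
\end{proof}

The gap alone would allow the polarizability of $H^\sigma$ to be as large as
$1/g_\sigma$. The next proposition shows that it is bounded. Step 2 of its proof
is our version of \cite[Proposition 7]{FGS}.

\begin{prop}\label{low}
Let $D=d_0(x)+c^{-1/2}\sum_id_i(x)\cdot\pi_i$ be permutation symmetric, with
fixed polynomials $d_0,d_i$. Then $\|D\Psi^\sigma\|\le C$ and, for all
$\lambda>0$,
\[
 \|\one_{(0,\lambda]}(K)D\Psi^\sigma\|\le C\lambda^{3/4}.
\]
In particular, $\|K^{-1/2}\one_{(0,\infty)}(K)D\Psi^\sigma\|\le C$.
\end{prop}

\begin{proof}
The first bound follows from Lemma~\ref{decay} and \eqref{pibound}. By this bound
and the gap we may assume that $\delta g_\sigma\le\lambda\le\delta/2$. Put
$\Lambda=2\lambda/\delta\le1$ and $s=\Lambda/c$. Then $s\ge2\sigma$, $g_s=\Lambda$
and $s\le1/c$, and the gap of $K^s$ is at least $2\lambda$. In this proof,
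$\lesssim$ allows powers of $L_s$ only.

\step{1} \emph{Comparison with $H^s$.} Confine the electrons of $H^\sigma$ to
$|x_i|<L_s$, split at $s$, and apply \eqref{U} with $\zeta=\chi^\sigma\chi_s$.
Since $\chi^\sigma\chi^s=\chi^s$ and $\chi_\sigma^2+\zeta^2=\chi_s^2$, the result
is
\[
 E^s+H_0+W+Y,\qquad H_0=K^s+\Hs .
\]
Let $\|u\|_+=\|(H_0+\Lambda)^{1/2}u\|$. Lemma~\ref{soft}, at scale $s$, and
$s^{3/2}\Lambda^{-1/2}\le s$ give
\begin{equation}\label{rel}
 |(W+Y)(u,u')|\lesssim s\,\|u\|_+\|u'\|_+ .
\end{equation}
By Lemma~\ref{decay}, the confinement changes $E^\sigma$ by $O(s^\infty)$. Thus
\eqref{rel} implies $|E^\sigma-E^s|\lesssim s\Lambda$. In particular,
$|E^\sigma-E^s|\le\lambda/2$ for small $\alpha$.

\step{2} \emph{Factorization.} Let $J$ be the cutoff function of
Lemma~\ref{decay} with $\ell=L_s$. On
$\mathcal L=\ran\one_{[0,\lambda]}(K^\sigma)$ define the contraction $X=U\iota J$,
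where $\iota$ is the embedding that comes with the splitting. Let $Q$ be the
projection onto the complement of $\Psi^s$, acting trivially on the soft photons.
We claim that, for unit vectors $\psi\in\mathcal L$,
\begin{equation}\label{fact}
 \|X\psi\|_+\le C\Lambda^{1/2},\qquad\|QX\psi\|_{K^s}\lesssim s .
\end{equation}
By Lemma~\ref{decay}, \eqref{pibound} and $c\le1/s$, we have
$\|[K^\sigma,J]\psi\|=O(s^\infty)$. Hence
\begin{equation}\label{sylv}
 (H_0+W+Y)X\psi=X(K^\sigma+E^\sigma-E^s)\psi+O(s^\infty).
\end{equation}
Pairing \eqref{sylv} with $X\psi$ and using \eqref{rel} gives the first bound in
\eqref{fact}. Now pair it with $QX\psi$, and let $m$ be the supremum of
$\|H_0^{1/2}QX\psi\|$ over unit vectors of $\mathcal L$. The operator
$K^\sigma+E^\sigma-E^s$ maps $\mathcal L$ to itself with norm at most
$3\lambda/2$, while $H_0\ge2\lambda$ on $\ran Q$. Therefore
\[
 m^2\le\tfrac34m^2+CL_s^C\,s\Lambda^{1/2}m .
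\]
Thus $m\lesssim s\Lambda^{1/2}$. Since $K^s+1\le C\Lambda^{-1}H_0$ on $\ran Q$,
the second bound in \eqref{fact} follows.

\step{3} Let $\psi$ be a unit vector in $\ran\one_{(0,\lambda]}(K^\sigma)$, and
let $D^s$ be the operator $D$ formed with the momenta $\pi_i$ of $H^s$. By
Lemma~\ref{decay}, we may insert $J$ on both sides of
$\sprod\psi{D\Psi^\sigma}$ at a cost $O(s^\infty)$. The transformation $U$ adds
$b_i$ to the momenta, and $\|b_iX\Psi^\sigma\|\lesssim s^{3/2}$. Hence
\[
 \big|\sprod\psi{D\Psi^\sigma}-\sprod{X\psi}{D^sX\Psi^\sigma}\big|\lesssim s .
\]
We have $\|D^su\|\lesssim\|u\|_{K^s}$ and
$(1-Q)D^s(1-Q)=\sprod{\Psi^s}{D^s\Psi^s}(1-Q)$. So \eqref{fact} shows that, up to
an error $\lesssim s$, the second scalar product equals
$\sprod{\Psi^s}{D^s\Psi^s}\sprod{X\psi}{X\Psi^\sigma}$. Finally,
$\sprod{X\psi}{X\Psi^\sigma}=\sprod\psi{J^2\Psi^\sigma}=O(s^\infty)$, because
$\psi\perp\Psi^\sigma$. Altogether,
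$|\sprod\psi{D\Psi^\sigma}|\le CL_s^Cs\le C\lambda^{3/4}$.
\end{proof}

We now turn to two atoms and fix
\[
 \sigma=r^{-49/50},\qquad\text{so that}\qquad\sigma r=r^{1/50}\to\infty .
\]
Let $E^D(r)$ be the ground state energy of $H(r)$ when $Z_j$ electrons are
confined to the ball of radius $L_\sigma$ around $y_j$, for $j=1,2$. Let $I_j$ be
the set of these electrons. Their positions are written as $y_j+x_i$, and any
antisymmetry is imposed within $I_1$ and within $I_2$.

\begin{prop}\label{decouple}
Let $H_1^\sigma$ and $H_2^\sigma$ act on two independent hard fields, and let
$W_j,Y_j$ be given by \eqref{WY} with $y=y_j$, $\zeta=\chi_\sigma$ and one common
soft field. Then
\[
 E^D(r)=\inf\spec\Big(H_1^\sigma+H_2^\sigma+\Hs+\sum_{j=1,2}(W_j+Y_j)\Big)
 +O(\sigma^\infty).
\]
\end{prop}

\begin{proof}
\step{1} \emph{The hard photons.} Split at $\sigma$ and add a second copy of the
hard field, so that the hard one-photon space acquires a factor $\C^2$. Multiply
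the hard coupling functions of $I_1$ by $n_0$ and those of $I_2$ by $n_\theta$,
where $n_\theta=(\cos\theta,\sin\theta)$. Call the resulting Hamiltonian
$H_\theta$, its ground state energy $E_\theta$, and its kinetic momenta $\pi_i$.
Then $E_0=E^D(r)$, and at $\theta=\pi/2$ the two atoms have independent hard
fields.

Let $K_\theta=H_\theta-E_\theta$, and let $\psi$ be a unit vector in
$\ran\one_{[0,\eps]}(K_\theta)$, with $0<\eps\le g_\sigma/2$. A trial state
without photons shows that $E_\theta\le C$. The potential is infinitesimally
bounded by $\sum_ip_i^2$, and $p_i^2\le2\pi_i^2+C(H_f/c+c)$. Hence
$\|\pi_i\psi\|^2\le Cc$. Define
\[
 \mathcal J_j(k)=\chi^\sigma(k)\sum_{i\in I_j}G_{x_i}(k)\pi_i,\qquad
 n'_\theta=(-\sin\theta,\cos\theta).
\]
Differentiating the form at fixed $\psi$ gives
\begin{align*}
 \partial_\theta H_\theta(\psi)
 &=\sum_{i\in I_2}\Rea\big\langle\pi_i\psi,
 \phi(n'_\theta\otimes\chi^\sigma G_{y_2+x_i})\psi\big\rangle\\
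 &=2\Rea\int\big\langle e^{-ik\cdot y_2}n'_\theta\otimes\mathcal J_2(k)\psi,
 a(k)\psi\big\rangle dk .
\end{align*}
No commutator term arises in the second line, because $G$ is transverse and
$n'_\theta\perp n_\theta$. We insert the formula of Lemma~\ref{pull} for
$a(k)\psi$. The contribution of $I_2$ drops out, again because
$n'_\theta\perp n_\theta$. What remains is
\begin{gather*}
 \partial_\theta H_\theta(\psi)=2\sin\theta\,\Rea\int_0^\infty dt\int
 e^{ik\cdot(y_2-y_1)}F_t(k)\,dk,\\
 F_t(k)=e^{-t\omega}\big\langle\mathcal J_2(k)\psi,
 e^{-tK_\theta}\mathcal J_1(k)e^{tK_\theta}\psi\big\rangle .
\end{gather*}
The function $F_t$ is smooth and supported in $|k|\ge\sigma$. Since
$|x_i|\le1/\sigma$ and $\|\pi_ie^{tK_\theta}\psi\|\le Cc^{1/2}e^{t\omega/2}$,
its derivatives of order $n$ are bounded by
\[
 C_n\sigma^{-n}\,c\,\omega^{-1}(1+|k|/c)^{-4}e^{-t\omega/4}.
\]
The integral of this bound over $t$ and $k$ is at most $C_n\sigma^{-n}$.
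Integration by parts gives $|\partial_\theta H_\theta(\psi)|\le C_n(\sigma
r)^{-n}$.

Use $\psi$ as a trial state for $H_{\theta'}$ and let $\eps\to0$. This yields
\[
 E_{\theta'}\le E_\theta+C_n(\sigma r)^{-n}|\theta'-\theta|
 +C(c)|\theta'-\theta|^2
\]
for all $\theta,\theta'$. Subdividing $[0,\pi/2]$ into small intervals, we obtain
$E_{\pi/2}-E_0=O(\sigma^\infty)$.

\step{2} \emph{The Coulomb interaction.} In $H_{\pi/2}$, translate the $j$th hard
field by $y_j$, and apply the product of the transformations \eqref{U} for the
two atoms. The result is the operator in the proposition, plus the electrostatic
interaction between the atoms, plus the function
$2\Rea\sprod{\omega^{1/2}\lambda^{(1)}}{\omega^{1/2}\lambda^{(2)}}$. By
neutrality, the electrostatic interaction equals
\[
 \sum_{i\in I_1,\,l\in I_2}\int_0^1\!\!\int_0^1\partial_t\partial_{t'}v(\mathsf y)
 \,dt\,dt',\qquad\mathsf y=y_1+tx_i-y_2-t'x_l .
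\]
The two extra terms therefore add up to
\[
 \frac1{2\pi^2}\sum_{i,l}\int_0^1\!\!\int_0^1dt\,dt'\int e^{ik\cdot\mathsf y}
 \kappa(k/c)^2\Big(\chi_\sigma^2\,x_i\cdot x_l
 +(\chi^\sigma)^2\frac{(k\cdot x_i)(k\cdot x_l)}{|k|^2}\Big)dk .
\]
The singularity at $k=0$ has cancelled. The amplitude is smooth, and its
derivatives of order $n$ are bounded by $C_nL_\sigma^2(\sigma+|k|)^{-n}$. Since
$|\mathsf y|\ge r/2$, the integral is $O(\sigma^\infty)$, uniformly in $x$.
\end{proof}

Next we simplify the soft coupling in two ways. We discard the soft modes with
\[
 \omega<\tau:=g_\sigma\sigma^{7/5},
\]
and we replace $\bE$ and $\bB$ by their Taylor polynomials of degree five at
$y_j$. The resulting operators $\tilde W_j,\tilde b_i,\tilde Y_j$ still obey
Lemma~\ref{soft}. They are finite sums
\begin{equation}\label{multi}
 \tilde W_j=\sum_nD_{j,n}F_{j,n},\qquad
 \tilde b_i=\frac1c\sum_{n\ \mathrm{magnetic}}d_{i,n}(x)F_{j,n}\quad(i\in I_j).
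\end{equation}
Here $F_{j,n}=\phi(f_{j,n})$ runs through the partial derivatives, of order
$|n|\le5$, of the components of $\bE$ and $\bB$ at $y_j$, so that
$|f_{j,n}(k)|\le C\omega^{1/2}|k|^{|n|}$. The $d_{i,n}$ are polynomials. For
electric $n$, the operator $D_{j,n}$ is a polynomial in $x$. For magnetic $n$,
it is $\frac1{2c}\sum_i(d_{i,n}\cdot\pi_i+\pi_i\cdot d_{i,n})$, and the bounds of
Proposition~\ref{low} hold for it with an extra factor $c^{-1/2}$.

Let $P_j$ be the projection onto $\Psi_j^\sigma$, and let $Q_j=1-P_j$. Being
simple, the ground state is invariant under rotations. Write $\tilde W_j$ in the
form \eqref{wk}. Then $e^{ik\cdot y_j}\sprod{\Psi_j^\sigma}{w(k)\Psi_j^\sigma}$
is a vector orthogonal to $k$ and invariant under rotations about $k$, so it
vanishes. Thus
\begin{equation}\label{PWP}
 P_j\tilde W_jP_j=0 .
\end{equation}
We may therefore subtract from each $D_{j,n}$ its ground state expectation
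without changing $\tilde W_j$, and we do so. Finally, let
\[
 \tilde H(z)=H_0+\sum_{j=1,2}\big(z_j\tilde W_j+z_j^2\tilde Y_j\big),\qquad
 H_0=K_1+K_2+\Hs .
\]
The operator $H_0$ has the simple eigenvalue $0$, with eigenvector
$\Phi_0=\Psi_1^\sigma\otimes\Psi_2^\sigma\otimes\Omega$, and no other spectrum
below $\tau$. Let $\cE(z)=\sum\cE_{mn}z_1^mz_2^n$ be the eigenvalue of
$\tilde H(z)$ that emerges from it.

\begin{prop}\label{expand}
$\displaystyle\big|E^D(r)-E_1-E_2-\cE_{22}\big|\lesssim g_\sigma\sigma^{31/5}$.
\end{prop}

\begin{proof}
\step{1} \emph{The two simplifications change the ground state energy by
$\lesssim g_\sigma\sigma^{31/5}$.} By Lemma~\ref{soft}, the soft coupling is small
relative to $H_0+1$, before and after each simplification. So a change of the
form by $\eta(H_0+1)$, with $\eta$ small, changes the ground state energy by
$O(\eta)$. The Taylor remainders satisfy the bounds of Lemma~\ref{soft} with an
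extra factor $\sigma^6$. They contribute
$\lesssim\sigma^{15/2}\le g_\sigma\sigma^{13/2}$.

The discarded modes have $|k|<\tau/c\le\sigma^{12/5}$. Mark their contributions
by a double prime and the others by a single prime. The terms to be removed are
\[
 \Hs''+\sum_jW_j''+\sum_i\big(b_i'\cdot b_i''+\tfrac12b_i''^2\big).
\]
In the vacuum of the discarded modes their expectation is $\lesssim(\tau/c)^4$.
For a lower bound we drop $b_i''^2$. As in Lemma~\ref{soft}, the terms linear in
the discarded field are, in the state $u$,
\[
 \lesssim(\tau/c)^{3/2}\|(H_0'+1)^{1/2}u\|\,\|(\Hs'')^{1/2}u\| .
\]
Together with $\Hs''$ they are thus bounded below by
$-CL_\sigma^C(\tau/c)^3(H_0'+1)$. As
$(\tau/c)^3\le\sigma^{36/5}\le g_\sigma\sigma^{31/5}$, the claim follows. The
same argument applies to a single atom.

\step{2} \emph{With $\|u\|_\tau=\|(H_0+\tau)^{1/2}u\|$,}
\begin{equation}\label{relbound}
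 |\tilde W_j(u,u')|\lesssim\sigma^{4/5}\|u\|_\tau\|u'\|_\tau,\qquad
 |\tilde Y_j(u,u')|\lesssim\sigma^{8/5}\|u\|_\tau\|u'\|_\tau .
\end{equation}
We have $\sigma^3g_\sigma/\tau=\sigma^{8/5}$. Hence Lemma~\ref{soft} gives the
second bound, and it gives the first one if $g_\sigma=1$. Suppose that
$g_\sigma=c\sigma$. By Lemma~\ref{soft} and the gap,
\[
 |\tilde W_j(Q_ju,Q_ju')|\lesssim\sigma^{3/2}g_\sigma^{-1/2}\|u\|_\tau\|u'\|_\tau
 \le\sigma\|u\|_\tau\|u'\|_\tau .
\]
By \eqref{multi} and Proposition~\ref{low},
\begin{align*}
 |\tilde W_j(Q_ju,P_ju')|
 &\le\sum_n\|K_j^{1/2}u\|\,\|K_j^{-1/2}D_{j,n}\Psi_j^\sigma\|\,\|F_{j,n}u'\|\\
 &\le C\sigma^{3/2}\|u\|_\tau\|(\Hs+g_\sigma)^{1/2}u'\|
 \le C\sigma^{4/5}\|u\|_\tau\|u'\|_\tau .
\end{align*}
Together with \eqref{PWP}, this proves \eqref{relbound}.

\step{3} By \eqref{relbound} there is $\varrho\ge2$, with
$\varrho^{-1}\lesssim\sigma^{4/5}$, such that
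\[
 \big\|(H_0+\tau)^{-1/2}(\tilde H(z)-H_0)(H_0+\tau)^{-1/2}\big\|\le\tfrac18
 \qquad\text{for }|z_1|,|z_2|\le\varrho .
\]
On the circle $|\zeta|=\tau/2$ we have $\|(H_0+\tau)(H_0-\zeta)^{-1}\|\le4$, so
this circle lies in the resolvent set of $\tilde H(z)$. By analytic perturbation
theory for forms \cite[Chapter VII]{Ka}, $\cE$ is analytic on the polydisc and
$|\cE|\le\tau/2$ there. For real $z$ it is the ground state energy, since
$\tilde H(z)\ge-\tau/8$. Cauchy's estimates give
\[
 \sum_{m+n\ge6}|\cE_{mn}|\le C\tau\varrho^{-6}\lesssim g_\sigma\sigma^{31/5}.
\]
Reversing the sign of the soft field shows that $\cE(-z)=\cE(z)$. For real $z_1$
the ground state of $\tilde H(z_1,0)$ lies in $\ran P_2$, so that
$\partial_{z_2}\cE(z_1,0)=0$ by \eqref{PWP}. Thus $\cE_{m1}=0$, and likewise
$\cE_{1n}=0$. It follows that
\[
 |\cE(1,1)-\cE(1,0)-\cE(0,1)-\cE_{22}|\lesssim g_\sigma\sigma^{31/5}.
\]
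By Proposition~\ref{decouple}, Lemma~\ref{decay} and Step 1, we have, up to
errors of the same size,
\[
 E^D(r)=E_1^\sigma+E_2^\sigma+\cE(1,1),\qquad E_1=E_1^\sigma+\cE(1,0),\qquad
 E_2=E_2^\sigma+\cE(0,1).
\]
The proposition follows by subtraction.
\end{proof}

\begin{prop}\label{fourth}
$\cE_{22}=-\alpha^6\hco(\alpha r)+o(1)\,r^{-6}\min(1,c/r)$.
\end{prop}

\begin{proof}
\step{1} \emph{An exact formula.} For $t>0$ define
\begin{gather*}
 R_{j,nn'}(t)=R_{j,n'n}(-t)
 =\sprod{D_{j,n}\Psi_j^\sigma}{e^{-tK_j}D_{j,n'}\Psi_j^\sigma},\\
 \cG_{nm}(t)=\sprod{f_{1,n}}{e^{-t\omega}f_{2,m}},\qquad
 \cG_{nm}(-t)=\sprod{f_{2,m}}{e^{-t\omega}f_{1,n}} .
\end{gather*}
If $n$ and $n'$ are both magnetic, we add to $R_{j,nn'}$ a point mass at $t=0$
of weight $-c^{-2}\sum_i\sprod{\Psi_j^\sigma}{d_{i,n}\cdot
d_{i,n'}\Psi_j^\sigma}$. It accounts for $\tilde Y_j$.

For fixed $\alpha$ and $r$, and uniformly for $z$ near $0$, the gap implies that
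\[
 \cE(z)=-\lim_{T\to\infty}T^{-1}\log\sprod{\Phi_0}{e^{-T\tilde H(z)}\Phi_0}.
\]
We expand the scalar product in its Dyson series. Each term factorizes into two
atomic expectations and a vacuum expectation, and terms linear in $z_1$ or in
$z_2$ vanish. The coefficients of $z_1^2$, $z_2^2$ and $z_1^2z_2^2$ are the
time-ordered vacuum expectations of $S_1$, $S_2$ and $S_1S_2$, where
\[
 S_j=\frac12\sum_{n,n'}\int_{[0,T]^2}R_{j,nn'}(t-t')F_{j,n}(t)F_{j,n'}(t')
 \,dt\,dt'
\]
and $F(t)$ is the free field at imaginary time. Apply Wick's theorem. The
contraction within each $S_j$ cancels in the logarithm, and the two remaining
pairings are equal. So the coefficient of $z_1^2z_2^2$ in the logarithm is
\[
 \frac12\sum\int_{[0,T]^4}R_{1,nn'}(t_1-t_1')R_{2,mm'}(t_2-t_2')
 \cG_{nm}(t_1-t_2)\cG_{n'm'}(t_1'-t_2').
\]
All four kernels decay exponentially. Dividing by $-T$ and passing to the Fourier
transforms $\hat R(\nu)=\int e^{i\nu t}R(t)dt$, we obtain
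\begin{equation}\label{E22}
 \cE_{22}=-\frac1{4\pi}\int_\R\tr\big[\hat R_1(\nu)\hat\cG(\nu)\hat R_2(\nu)
 \hat\cG(-\nu)^T\big]d\nu .
\end{equation}

\step{2} \emph{Higher multipoles.} Let $\ell(\nu)=(1+|\nu|)^{-1}+c^{-1}$ and
$m_\sigma(\nu)=\min(1,c\sigma/|\nu|)$. Proposition~\ref{low} gives
$|\hat R_{j,nn'}|\le C\ell$, and even $|\hat R_{j,nn'}|\le Cc^{-1/2}\ell$ if one
of the indices is magnetic. Moreover,
\begin{equation}\label{Ghat}
 \hat\cG_{nm}(\nu)=\sprod{f_{1,n}}{(\omega-i\nu)^{-1}f_{2,m}}
 +\sprod{f_{2,m}}{(\omega+i\nu)^{-1}f_{1,n}},
\end{equation}
so that $|\hat\cG_{nm}|\le C\sigma^{3+|n|+|m|}m_\sigma$. Since
$\int\ell^2m_\sigma^2\,d\nu\le Cg_\sigma$, the terms of \eqref{E22} with an index
of positive order add up to $O(g_\sigma\sigma^7)$.

\step{3} \emph{Removal of the cutoffs.} Put $y=y_1-y_2$ and $\varkappa=\nu/c$.
For indices of order zero, \eqref{Ghat} becomes, after the substitution
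$k\to-k$ in its second term,
\[
 \hat\cG(\nu)=\frac1{2\pi^2}\int_{\omega\ge\tau}\chi_\sigma(k)^2\kappa(k/c)^2
 e^{ik\cdot y}\mathcal M(k,\varkappa)\,dk .
\]
The electric and the magnetic diagonal block of $\mathcal M$ are both
$(|k|^2-kk^T)/(|k|^2+\varkappa^2)$. The other entries are $0$ or
$\pm i\varkappa k_a/(|k|^2+\varkappa^2)$. Thus $\mathcal M$ is homogeneous of
degree zero in $(k,\varkappa)$, smooth away from the origin, and bounded by
$C\min(1,|k|/|\varkappa|)$.

Replacing $\kappa$ by $1$ and restoring the modes $\omega<\tau$ changes
$\hat\cG$ by $O(\sigma^5m_\sigma)$. For $n\ge4$, the $k$-derivatives of order $n$
of $(1-\chi_\sigma^2)\mathcal M$ have $L^1$-norm at most
$C_n\sigma^{3-n}m_\sigma$. Hence removing $\chi_\sigma$ changes $\hat\cG$ by at
most $C_n\sigma^3(\sigma r)^{-n}m_\sigma$. At the cost of an error
$O(g_\sigma\sigma^8)$ in \eqref{E22}, we may therefore replace $\hat\cG$ by the
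matrix $\hat\cG^0$ whose diagonal blocks and other non-zero entries are,
respectively,
\[
 (\nabla\nabla^T-\Delta)\frac{e^{-|\varkappa||y|}}{|y|}\qquad\text{and}\qquad
 \pm\varkappa\,\partial_a\frac{e^{-|\varkappa||y|}}{|y|}.
\]

\step{4} We have $|\hat\cG^0(\nu)|\le Cr^{-3}e^{-|\nu|r/2c}$. The terms with a
magnetic index are thus bounded by
\[
 Cc^{-1/2}r^{-6}\int\ell(\nu)^2e^{-|\nu|r/c}d\nu\le Cc^{-1/2}r^{-6}\min(1,c/r).
\]
By rotation invariance, the electric dipole block of $\hat R_j$ is
$\beta_j^\sigma(\nu)$ times the identity, where $\beta_j^\sigma$ is formed like
$\beta_j$ from the spectral measure $\mu_j^\sigma$ of $K_j$ in the state
$d\Psi_j^\sigma$. With $t=\alpha|\nu|r$, the electric block of $\hat\cG^0$ has
the eigenvalue $2r^{-3}e^{-t}(1+t)$ and the double eigenvalue
$-r^{-3}e^{-t}(1+t+t^2)$. The sum of their squares is $2r^{-6}e^{-2t}P(t)$. The
electric dipole part of \eqref{E22} therefore equals
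\[
 -\frac1{\pi r^6}\int_0^\infty\beta_1^\sigma(\nu)\beta_2^\sigma(\nu)
 e^{-2\alpha\nu r}P(\alpha\nu r)\,d\nu .
\]

By Lemma~\ref{gap}, $\mu_j^\sigma\to\mu_j$ weakly, and by Proposition~\ref{low},
$\mu_j^\sigma([0,\lambda])\le C\lambda^{3/2}$. The functions
$\lambda\mapsto2\lambda/(\lambda^2+\nu^2)$ are bounded by $2/\lambda$ and are
equicontinuous away from $0$. Hence $\beta_j^\sigma\to\beta_j$ uniformly in
$\nu$. Both functions are bounded by $C/(1+\nu)$, so that
\[
 |\beta_1^\sigma\beta_2^\sigma-\beta_1\beta_2|\le o(1)(1+\nu)^{-3/2}.
\]
Replacing $\beta_j^\sigma$ by $\beta_j$ thus costs $o(1)r^{-6}\min(1,c/r)$.
The errors of Steps 2 and 3 are of this size too, because
$g_\sigma\le r^{1/50}\min(1,c/r)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
We have $g_\sigma\sigma^{31/5}\le r^{-6.05}\min(1,c/r)$. Hence
Propositions~\ref{expand} and \ref{fourth} give
\[
 E^D(r)-E_1-E_2=-\alpha^6\hco(\alpha r)+o(1)\,r^{-6}\min(1,c/r).
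\]
In particular $E^D(r)=E_1+E_2+o(1)$, and Lemma~\ref{confine} shows that
$E(r)=E^D(r)+O(\sigma^\infty)$. This error is negligible, since
$\min(1,c/r)\ge1/r$. Finally, restricting the integral in \eqref{hco} to
$\nu\le\min(1,c/r)$ shows that $\alpha^6\hco(\alpha r)\ge
C^{-1}r^{-6}\min(1,c/r)$. The theorem follows.
\end{proof}

\section{The Schr\"odinger Limit}\label{sec:schr}

The pair creation term in $:\!A^2\!:$ does not become small as $\alpha\to0$. In
this section we remove it by a transformation that is close to the identity in
norm, though not in the form norm.

\begin{prop}\label{dress}
Let $V$ and $H^S$ be as in Theorem~\ref{thm:schr}. There is an operator $S$,
acting pointwise in the electron positions and commuting with permutations, such
that $\|S^{\pm1}-1\|\le C\alpha$, $\|S^{\pm1}u\|_1\le C\|u\|_1$, and
\[
 \big|(T_N+V)(Su)-(H^S+H_f-Na_0)(u)\big|\le C\alpha^{1/2}\|u\|_1^2 .
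\]
\end{prop}

\noindent\emph{Remark.} The proof uses only the size of the coupling function on
$|k|<1$, and it is compatible with Dirichlet conditions. The proposition
therefore also applies to $H^\sigma$, with an additional error
$\lesssim\sigma^2\|u\|^2$ due to $N_{\chi_\sigma}$ and to the change in the normal
ordering constant.

\begin{proof}
We call a term \emph{small} if it is $O(c^{-1/2})\|u\|_1^2$, and we use the
corresponding notion for sesquilinear expressions. Let
$t_0=\frac12\sum_ip_i^2+H_f$.

\step{1} Write $G=G^<+G^>$ according to $|k|<1$ or $|k|\ge1$, and write
$a_i=a(G_{x_i})=a_i^<+a_i^>$. Then
\[
 \|G\|^2\le Cc,\qquad\|\omega^{-1/2}G\|^2\le C/c,\qquad
 \|\omega^{-1/2}G^<\|^2\le C/c^2 .
\]
By transversality,
\[
 T_N(u)=t_0(u)+\sum_i\Big(2\Rea\sprod{p_iu}{a_iu}+\|a_iu\|^2
 +\Rea\sprod{a_i^*u}{a_iu}\Big).
\]
The first two terms in the sum are small. In the third we may replace $a_i$ by
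$a_i^>$, the difference being bounded by
$Cc^{1/2}\|u\|_1\|a_i^<u\|$, which is small. Let $P_0$ project onto the states
without photons in $|k|\ge1$, and let $Q_0=1-P_0$. Since
$\|Q_0u\|\le c^{-1/2}\|u\|_1$, we have $\|a_i^{>*}Q_0u\|\le C\|u\|_1$. Hence
$\sprod{a_i^{>*}Q_0u}{a_i^>u}$ is small, and
\begin{equation}\label{TN}
 T_N(u)=t_0(u)+2\Rea\sprod u{\Xi u}+\text{small},\qquad
 \Xi=\sum_i|\xi_{x_i}\rangle\langle\Omega| .
\end{equation}
Here the rank one operators act on the Fock space over $|k|\ge1$, and
$\xi_x=\frac12a^*(G_x^>)\cdot a^*(G_x^>)\Omega=e^{-iP_f\cdot x}\xi_0$.

\step{2} Define
\[
 \eta_x=(\tfrac12P_f^2+H_f)^{-1}\xi_x,\qquad
 \Gamma=\sum_i|\eta_{x_i}\rangle\langle\Omega|,\qquad S=1-\Gamma .
\]
The substitution $k\to ck$ shows that $\|\eta_x\|\le C/c$ and
$\|P_f\eta_x\|+\|H_f^{1/2}\eta_x\|\le C$. Also $\Gamma=Q_0\Gamma P_0$, so that
$S^{-1}=1+\Gamma$. This proves the bounds on $S^{\pm1}$. We claim that
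\begin{equation}\label{tGamma}
 t_0(u',\Gamma u)=\sprod{u'}{\Xi u}+\text{small}.
\end{equation}
Indeed, let $\Gamma_i'=[p_i,\Gamma]=-|P_f\eta_{x_i}\rangle\langle\Omega|$, and let
$H_f^<$ be the energy of the modes $|k|<1$. One integration by parts and
$(-\frac12\Delta_x+H_f)\eta_x=\xi_x$ give
\[
 t_0(u',\Gamma u)-\sprod{u'}{\Xi u}
 =\frac12\sum_i\Big(\sprod{p_iu'}{\Gamma p_iu}
 +\sprod{Q_0u'}{\Gamma_i'\cdot p_iu}\Big)
 +\big\langle(H_f^<)^{1/2}u',\Gamma(H_f^<)^{1/2}u\big\rangle .
\]
All terms on the right are small, which proves \eqref{tGamma}. Since
$\Xi Su=\Xi u$, it follows from \eqref{TN} and \eqref{tGamma} that
\[
 T_N(Su)=t_0(u)-\Rea\sprod{\Gamma u}{\Xi u}+\text{small}.
\]

\step{3} The operator $\Gamma^*\Xi$ is $P_0$ times the function
$\sum_{i,l}\sprod{\eta_{x_i}}{\xi_{x_l}}$. Rescaling the momenta and restoring
the modes $|k|<1$ gives
\[
 \sprod{\eta_x}{\xi_{x'}}=F(c(x-x'))+O(c^{-2}),\qquad
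 F(y)=\iint e^{i(k+k')\cdot y}M(k,k')\,dk\,dk',
\]
where $F(0)=a_0$ and $M$ is a constant multiple of
\[
 \frac{\kappa(k)^2\kappa(k')^2\tr\big(\Pi(k)\Pi(k')\big)}
 {|k||k'|\big(|k|+|k'|+\frac12|k+k'|^2\big)} .
\]
Since $\nabla_kM$ is integrable, $|F(y)|\le C/|y|$. By Hardy's inequality the
terms with $i\ne l$ are small. The others give $Na_0\|u\|^2$, up to a small term.

Finally, \eqref{newton} and Hardy's inequality show that $V-V^S$ is small and
that $|\sprod{\Gamma u}{V^Su'}|\le C\alpha\|u\|\,\|u'\|_1$. Hence
$V(Su)-V^S(u)$ is small.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:schr}}]
Let $X=T_N+V+Na_0+M$ and $X_0=H^S+H_f+M$. Choose $M$ so large that
$X_0(u)\ge C^{-1}\|u\|_1^2$. As maps from the form domain to its dual,
$S^*XS=X_0+O(\alpha^{1/2})$ by Proposition~\ref{dress}. Thus
$X^{-1}=SX_0^{-1}S^*+O(\alpha^{1/2})$ in operator norm, and the first assertion
follows from $\|S-1\|\le C\alpha$. The second is obtained by comparing the norms
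of the two resolvents.
\end{proof}

\appendix
\section{Localization and Spectral Estimates}\label{app}

Throughout this appendix, $\alpha$ and $\sigma$ are small, and (i) and (ii) are
assumed. We use the IMS formula: for the Hamiltonians $K$ considered here and
for real, bounded Lipschitz functions $J(x)$,
\[
 K(J\psi)=\Rea K(J^2\psi,\psi)+\tfrac12\big\||\nabla J|\psi\big\|^2 .
\]

\begin{lemma}[Exponential decay]\label{decay}
Let $K$ be $K^\sigma$ or $H_j-E_j$. For all
$\psi\in\ran\one_{[0,\delta]}(K)$,
\[
 \|e^{\sqrt\delta|x|}\psi\|_1\le C\|\psi\| .
\]
Let $J(x)=\prod_i\chi_1(2x_i/\ell)$, with $\ell$ large. Then $J$ is supported in
$|x_i|\le\ell$, and confining the electrons to this region raises the ground
state energy by at most $Ce^{-\sqrt\delta\ell}$.
\end{lemma}

\begin{proof}
By Persson's theorem, $H_j^S-E_j^S\ge\frac{15}4\delta$ on functions supported in
$|x|\ge\rho/2$, if $\rho$ is large. By Proposition~\ref{dress}, the ground state
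energy of the atom is $E_j^S-Z_ja_0+o(1)$, and, since $S$ preserves supports,
$K\ge\frac72\delta$ on such functions. A partition of unity then gives
\[
 K\ge3\delta-C\one_{\{|x|\le\rho\}}
\]
for a fixed large $\rho$. Let $f=\min(\sqrt\delta|x|,n)$ and
$M=\|e^f\one_{[0,\delta]}(K)\|$. For a unit vector $\psi$ in the spectral
subspace, $K\psi$ lies in the same subspace and has norm at most $\delta$. Hence
\[
 3\delta\|e^f\psi\|^2-C\le K(e^f\psi)
 \le\Rea\sprod{e^f\psi}{e^fK\psi}+\tfrac\delta2\|e^f\psi\|^2
 \le\tfrac32\delta M^2 .
\]
Taking the supremum over $\psi$, we find that $M$ and $K(e^f\psi)$ are bounded
independently of $n$. This proves the first claim. For the second, apply the IMS
formula to $J\psi$ with $\psi\in\ran\one_{[0,\eps]}(K)$, and let $\eps\to0$.
\end{proof}

\begin{lemma}[Pull-through formula]\label{pull}
Let $K$ be $K^\sigma$, or the operator $K_\theta$ of
Proposition~\ref{decouple}. Write $\pi_i=p_i+\phi(G_i)$ and
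$\mathcal J(k)=\sum_iG_i(k)\pi_i$. If $\psi\in\ran\one_{[0,\eps]}(K)$, then, for
almost all $k$ with $\omega(k)\ge2\eps$,
\[
 a(k)\psi=-\int_0^\infty e^{-t(K+\omega)}\mathcal J(k)e^{tK}\psi\,dt .
\]
\end{lemma}

\begin{proof}
Let $f$ have compact support in $\{\omega\ge2\eps\}$, and let
$\mathcal J(f)=\int\bar f\cdot\mathcal J\,dk$. Weyl operators $e^{is\phi(f)}$
preserve the form domain. Conjugating $K$ with them and differentiating at $s=0$
gives $[a(f),K]=a(\omega f)+\mathcal J(f)$, weakly on $D(K)$. Hence
$e^{-tK}a(e^{-t\omega}f)e^{tK}\psi$ has the weak derivative
$e^{-tK}\mathcal J(e^{-t\omega}f)e^{tK}\psi$. It tends to zero as $t\to\infty$,
and integration over $t$ proves the lemma.
\end{proof}

\begin{lemma}[Spectral gap]\label{gap}
The space $\ran\one_{[0,\delta g_\sigma]}(K_j^\sigma)$ is one-dimensional. The
spectral measure $\mu_j^\sigma$ of $K_j^\sigma$ in the state $d\Psi_j^\sigma$
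converges weakly to $\mu_j$ as $(\alpha,\sigma)\to(0,0)$.
\end{lemma}

\begin{proof}
Let $\psi$ be a unit vector in this space. Lemma~\ref{pull} applies to all hard
modes, since $\omega\ge c\sigma\ge2\delta g_\sigma$. Using $\pi_i=i[K,x_i]$, we
write
\[
 \mathcal J(k)=\chi^\sigma\sum_i\Big(iG_0[K,x_i]+(G_{x_i}-G_0)\pi_i\Big).
\]
In the first term we integrate by parts in $t$:
\[
 \int_0^\infty e^{-t(K+\omega)}[K,x_i]e^{tK}\psi\,dt
 =x_i\psi-\omega\int_0^\infty e^{-t(K+\omega)}x_ie^{tK}\psi\,dt .
\]
This vector is bounded by Lemma~\ref{decay}. In the second term,
$|G_{x_i}-G_0|\le|G_0||k||x_i|$. By Lemma~\ref{decay} and \eqref{pibound}, it
contributes at most $C|G_0||k|c^{1/2}/\omega\le C|G_0|$. Thus
$\|a(k)\psi\|\le C\omega^{-1/2}$, and the expected number of photons with
$|k|\le1$ is $O(1/c)$. So is the number with $|k|\ge1$, because
$\|H_f^{1/2}\psi\|\le C$. Hence $\psi$ is within $o(1)$ of the vacuum sector.

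By Proposition~\ref{dress}, $u=S^{-1}\psi=\psi+o(1)$ satisfies
$(H_j^S-E_j^S)(u)\le K(\psi)+o(1)$. By the choice of $\delta$,
\[
 |\sprod{\varphi_j\otimes\Omega}\psi|^2\ge1-\frac{K(\psi)}{4\delta}-o(1)
 \ge\frac34-o(1).
\]
No unit vector of the subspace is orthogonal to $\varphi_j\otimes\Omega$, so its
dimension is one. The same inequality shows that
$\Psi_j^\sigma\to\varphi_j\otimes\Omega$ for a suitable choice of phases. By
Lemma~\ref{decay}, $d\Psi_j^\sigma\to d\varphi_j\otimes\Omega$.

The proof of Theorem~\ref{thm:schr} shows that the resolvent of $K_j^\sigma$
differs in norm by $o(1)$ from that of $H_j^S-E_j^S+H_f$ with Dirichlet
conditions at $|x_i|=L_\sigma$. As $L_\sigma\to\infty$, the Dirichlet resolvents
of $H_j^S$ converge strongly to the resolvent without boundary conditions. This
gives the convergence of the spectral measures.
\end{proof}

\begin{lemma}[Confinement of two atoms]\label{confine}
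There is $\gamma_0>0$ such that, with $\sigma=r^{-49/50}$,
\[
 E^D(r)\ge E(r)\ge\min\big(E^D(r),\,E_1+E_2+\gamma_0\big)-O(\sigma^\infty).
\]
\end{lemma}

\begin{proof}
Let $L=L_\sigma$ and $\mathsf d(x)=\min\max_i|x_i-y_{j(i)}|$, where the minimum is
over all assignments $i\mapsto j(i)$ of $Z_1$ electrons to the first nucleus and
$Z_2$ to the second. The set $\{\mathsf d<L\}$ is a disjoint union of products of
balls, which are permuted transitively by the symmetric group. Hence $E^D(r)$ is
the ground state energy of $H(r)$ with Dirichlet conditions on this set. This
proves the first inequality.

\step{1} Let $4\gamma_0$ be the smallest of the differences in (ii). Choose a
partition of unity $u_1^2+u_2^2+u_3^2=1$ on $\R^3$, with gradients $O(1/L)$, such
that $u_j$ is supported in $|x-y_j|<L/2$ for $j=1,2$, and $u_3$ vanishes within
distance $L/4$ of the nuclei. Apply it to each electron. Consider a product with
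$n_1$ factors $u_1$ and $n_2$ factors $u_2$. Dropping the kinetic energy of the
remaining electrons and the repulsion between different groups, we see that on
its support
\[
 H^S(r)\ge E_1^S(n_1)+E_2^S(n_2)-C/L .
\]
Products with $(n_1,n_2)=(Z_1,Z_2)$ vanish on $\{\mathsf d\ge L/2\}$. So
$H^S(r)\ge E_1^S+E_2^S+3\gamma_0$ on functions supported in this set, for large
$r$. By Proposition~\ref{dress}, $H(r)\ge E_1+E_2+2\gamma_0$ on such functions.

\step{2} Let $\Theta=0$ on $[0,L/2]$ and $\Theta=\pi/2$ on $[L,\infty)$, and in
between let
\[
 \Theta(t)=\frac\pi2\,\frac{e^{a(t-L/2)}-1}{e^{aL/2}-1}.
\]
Then $0\le\Theta'\le a\Theta+Ce^{-aL/2}$. For a fixed small $a>0$ it follows
that $\frac12\Theta'^2\le\gamma_0\sin^2\Theta+Ce^{-aL}$. We apply the IMS formula
to $J_1=\cos\Theta(\mathsf d)$ and $J_2=\sin\Theta(\mathsf d)$. Since
$|\nabla\mathsf d|\le1$, Step 1 gives
\[
 H(r)(\psi)\ge E^D(r)\|J_1\psi\|^2+(E_1+E_2+\gamma_0)\|J_2\psi\|^2
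 -Ce^{-aL}\|\psi\|^2 .
\]
This proves the second inequality.
\end{proof}

\end{document}
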